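# Discontinuous Galerkin methods without limiters converge through shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the classical semi-discrete discontinuous Galerkin (DG) method, with no limiter and no artificial viscosity, for one-dimensional conservation laws with uniformly convex flux. We prove a uniform $L^\infty$ bound and convergence to the entropy solution for all times. The $L^2$ error is $O(\sqrt{h\log(1/h)})$, which is optimal up to the logarithm when a shock is present. For degree $k=1$ this holds for all bounded data. For arbitrary $k$ it holds for all data in an $L^\infty$ neighbourhood of a non-sonic state, and for all bounded data once a linear penalty on derivative jumps is added. For even $k$ and for $k=3$, we show that the estimate for the unmodified method fails near a sonic state.

## 1. Introduction

Let $U$ be the entropy solution of
$$U_t+f(U)_x=0\quad(x\in\mathbb R,\ t>0),\qquad U(\cdot,0)=U_0\in L^\infty(\mathbb R),$$
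where $f\in C^2$ and $0<m\le f''\le 1/m$. Periodic data are included. A state is *sonic* if $f'$ vanishes there.

Take cells $I_j=(x_j,x_{j+1})$ with $\rho h\le |I_j|\le h$, and a degree $k\ge1$. The approximation $u_h(\cdot,t)$ belongs to $\mathbb P^k$ on each cell. Let $u_j^\pm$ be its traces at $x_j$. Put $\hat f_j=\hat f(u_j^-,u_j^+)$ and $J_j^l=\partial_x^lu_h(x_j^+)-\partial_x^lu_h(x_j^-)$. The scheme requires, for all $j$ and all $p\in\mathbb P^k$,
$$
\begin{aligned}
&\int_{I_j}\big(\partial_tu_h\,p-f(u_h)p'\big)dx+\hat f_{j+1}p(x_{j+1})-\hat f_jp(x_j)\\
&\qquad=\alpha\sum_{l=1}^kh^{2l}\big(J^l_{j+1}p^{(l)}(x_{j+1})-J^l_jp^{(l)}(x_j)\big).
\end{aligned}\tag{1.1}
$$
The initial value is the $L^2$ projection of $U_0$. Our main concern is $\alpha=0$, the classical DG method [CS, JS]. For $\alpha>0$, the right side is a consistent linear penalty of the kind used in [BH].

The numerical flux is a locally Lipschitz E-flux:
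$$(b-a)\big(f(y)-\hat f(a,b)\big)\ge0\quad\text{for all $y$ between $a$ and $b$}.$$

### Previous results

Jiang and Shu [JS] proved in 1994 that the classical method satisfies a cell entropy inequality for the square entropy. For convex $f$ this identifies any bounded strong limit as the entropy solution. It gives neither boundedness nor compactness. To my knowledge, convergence of the unmodified method after shock formation has remained open for every $k\ge1$. The closest results are these.

* **Smooth solutions.** Zhang and Shu [ZS] proved error estimates for DG. Ranocha [R] and Chen, Liu and Shu [CLS] treated entropy-conservative and entropy-stable schemes.
* **Shocks, with added nonlinear viscosity.** Jaffré, Johnson and Szepessy [JJS] proved convergence of shock-capturing DG. Cockburn and Gremaud [CG] obtained the $L^1$ rate $h^{1/4}$. Both works allow general fluxes and several dimensions.
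* **Shocks, with added nonlinear damping.** Wei and Shu [WS] recently proved convergence of a damped DG method for strictly convex fluxes. They assume a uniform $L^\infty$ bound and use compensated compactness, which gives no rate. They note that the dissipation they need is absent from classical DG.
* **Other schemes.** Monotone schemes have the $L^1$ rate $h^{1/2}$ [K]. Rates also follow from a discrete one-sided Lipschitz bound [NT], which is not available for DG. Convergence of high-order ENO-based entropy-stable schemes is announced in [LW].

### New results

Let $u_*\in\mathbb R$ and $M>0$, with $M\ge|f'(u_*)|$. Assume
$$|\hat f(a,b)-f(a)|\le\Lambda M|a-b|\qquad\text{for }a,b\in[u_*-M,u_*+M].\tag{1.2}$$
The Godunov, Engquist–Osher and local Lax–Friedrichs fluxes satisfy this for every such $M$, with $\Lambda=1+1/m$.

**Theorem 1.** *There are $\varepsilon_0,C>0$, depending only on $k,m,\rho,\Lambda$, with the following property. Suppose that $\|U_0-u_*\|_\infty\le\varepsilon_0M$ and that one of the following holds:*

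* **(I)** $\alpha=0$ *and* $k=1$;
* **(II)** $\alpha=0$, $k\ge1$, *and* $M=|f'(u_*)|$;
* **(III)** $\alpha=M$ *and* $k\ge1$.

*Then $u_h$ exists for all time. For all $h,t>0$ and every bounded interval $\mathcal I$,*
$$\|u_h(\cdot,t)-u_*\|_\infty\le M,\tag{1.3}$$
$$\Big|\int_{\mathcal I}(u_h-U)(x,t)\,dx\Big|\le CMh\log\Big(2+\frac{Mt}h\Big),\tag{1.4}$$
$$\int_{\mathcal I}|u_h-U|^2(x,t)\,dx\le CM^2\Big(1+\frac{|\mathcal I|}{Mt}\Big)\,h\log\Big(2+\frac{Mt}h\Big).\tag{1.5}$$

Cases (I) and (III) cover every bounded datum, because $M$ can be taken large. Case (II) restricts the amplitude of the data, independently of $h$, but not their variation or the number of shocks. Applied to the flux $f(u)-cu$, it also covers every bounded datum and every $k$ on a mesh translating at a sufficiently large speed $c$. No a priori bound on $u_h$ is assumed.

The powers of $h$ in (1.4) and (1.5) are optimal. Indeed, suppose that $U(\cdot,t)$ is a step function with its jump at a cell midpoint. By scaling, every piecewise polynomial makes each left side at least a constant times $h$ for a suitable $\mathcal I$. Estimate (1.5) also gives Kuznetsov's $L^1$ rate $h^{1/2}$, locally and up to a logarithm.

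Some restriction in case (II) is necessary.

**Theorem 2.** *Let $f(u)=u^2/2$ and $\alpha=0$, and let $k$ be even or $k=3$. Use uniform meshes and any consistent flux. For every $\varepsilon>0$ there are data $U_0^h$ with $\|U_0^h\|_\infty\le\varepsilon$ whose entropy solutions $U^h$ satisfy*
$$\liminf_{h\to0}\|u_h(\cdot,1)-U^h(\cdot,1)\|_{L^2(0,1)}>0.$$

These data depend on $h$. I do not settle whether the unmodified method with $k\ge2$ converges for each fixed datum outside case (II). Quadrature and time discretization are not treated.

### Method

The starting point is the argument of [CLS], a discrete form of the Dafermos–DiPerna relative entropy method. One compares the scheme with a smooth solution in an entropy-based energy. The leading volume terms cancel, entropy stability controls the interfaces, and an $L^\infty$ continuation argument closes the estimate. A remainder cubic in the error is left over. In [CLS] it is controlled by $\|U-u_h\|_\infty\le h$, which is false at a shock.

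We multiply the energy by $\exp(-\lambda W)$, where $W$ is the *primitive of the error*. The cubic flux then produces a quartic term with a good sign, which absorbs the DG consistency errors. The weight also makes the comparison one-sided. Since the primitive of $U$ is an envelope of regular solutions, by the Hopf–Lax formula, comparison with regular solutions is enough.

The quartic expression is the one in Tartar's compensated compactness argument. Its link with Hamilton–Jacobi equations underlies the single-entropy uniqueness theory [P, DOW], made quantitative in [LO]. A relative entropy approach to that theory, using shifts, is in [KV]. Case (II) of Lemma 5 is a hypocoercivity construction in the style of Kawashima and Villani [V].

## 2. The scheme as a pair of balance laws

Replace $x$, $t$ and $u_h$ by $x/h$, $Mt/h$ and $(u_h-u_*)/M$. Replace $f$ by $M^{-2}(f(u_*+M\,\cdot)-f(u_*))$, and $\hat f$ accordingly. This preserves $m,\rho,\Lambda$ and reduces us to
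$$h=M=1,\qquad u_*=0,\qquad f(0)=0,\qquad |f'(0)|\le1,\qquad \alpha\in\{0,1\}.$$
Write $u=u_h$. The scheme is an ODE in the Banach space of bounded piecewise polynomials, with right side Lipschitz on bounded sets.

In Sections 2–5 we assume $|u|\le1$ on a finite time interval $[0,T]$. Constants $c,C>0$ depend only on $k,m,\rho,\Lambda$. A subscript $A$ or $n$ indicates further dependence on that parameter.

Define $J_j=(J_j^0,\dots,J_j^k)$ and
$$o_j=\operatorname*{osc}_{I_{j-1}\cup I_j}u,\qquad D_j=\int_{u_j^-}^{u_j^+}(f(y)-\hat f_j)\,dy+\alpha\sum_{l=1}^k(J^l_j)^2\ge0,$$
$$d_j=D_{j-1}+D_j+D_{j+1},\qquad s_j=(d_j+o_j^4)^{1/2}.$$
We identify each sequence with the step function whose value on $I_j$ is its $j$-th term. All these quantities are bounded by $C$. Inverse inequalities give $|J_j|\le Co_j$, and $|\partial_x^lu|\le Co_j$ on $I_{j-1}\cup I_j$ for $l\ge1$.

**Lemma 3.** *We have $|f(u_j^\pm)-\hat f_j|^2+|J_j^0|^3\le CD_j$. If $|f'|\ge1/2$ between $u_j^-$ and $u_j^+$, then also $|J_j^0|^2\le4D_j$.*

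*Proof.* The function $g=f-\hat f_j$ has one sign on the interval $E$ between the traces, and $D_j\ge\int_E|g|$. By (1.2), $|g'|\le C$ and $|g(u_j^\pm)|\le C|E|$, with a common constant $C$. Hence $\int_E|g|\ge g(u_j^\pm)^2/(2C)$.

Next put $r=|E|/3$. Integrating $g(y)-2g(y+r)+g(y+2r)\ge mr^2$ over the first third of $E$ gives $2\int_E|g|\ge mr^3$.

Finally, a function of one sign with $|g'|\ge1/2$ satisfies $\int_E|g|\ge|E|^2/4$. ∎

**Lemma 4.** *Let $q(u)=\int_0^uyf'(y)\,dy$. There are functions $R,K,\Psi$ such that, in distributions,*
$$u_t+(f(u)+R)_x=0,\qquad \Big(\frac{u^2}2\Big)_t+\big(q(u)+uR-K\big)_x=-\sum_jD_j\delta_{x_j},\tag{2.1}$$
$$R=\Psi_x,\qquad |R|+|\Psi|\le Cs,\qquad |K|\le Cs^{3/2}.\tag{2.2}$$
*Moreover,*
$$|u_t+f'(u_j^-)u_x|\le Cs_j\quad\text{on }I_{j-1}\cup I_j.\tag{2.3}$$

*Proof.* On $I_j$ put $F=\hat f_j-\int_{x_j}^xu_t$ and $R=F-f(u)$. Taking $p=1$ in (1.1) shows that $F$ is continuous, so $u_t+F_x=0$. Integration by parts turns (1.1) into
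$$\int_{I_j}Rp'=\alpha\sum_{l=1}^k\big(J^l_{j+1}p^{(l)}(x_{j+1})-J^l_jp^{(l)}(x_j)\big).\tag{2.4}$$

On either of $I_{j-1},I_j$, the endpoint values of $R$ and its moments against $\mathbb P^{k-1}$ are $O(\sqrt{d_j})$, by Lemma 3 and (2.4). On the same cell, the polynomial
$$\tilde R=F-f(u_j^-)-f'(u_j^-)(u-u_j^-)\in\mathbb P^{k+1}$$
differs from $R$ by $O(o_j^2)$. These endpoint values and moments determine an element of $\mathbb P^{k+1}$. Therefore $\|\tilde R\|_{C^1}\le Cs_j$. This proves $|R|\le Cs$. It also proves (2.3), since $u_t+f'(u_j^-)u_x=-\tilde R_x$.

On $I_j$ define
$$\Psi=\alpha J_j^1+\int_{x_j}^xR,\qquad K=\alpha\sum_{l=1}^kJ_j^l\,\partial_x^lu(x_j^+)+\int_{x_j}^xu_xR.$$
The bounds in (2.2) follow because $o\le s^{1/2}$. By (2.4) with $p=x$, the function $\Psi$ is continuous. By (2.4) with $p=u$, the jump of $K$ at $x_j$ is $\alpha\sum_{l\ge1}(J_j^l)^2$.

The entropy flux in (2.1) equals $uF-\int_0^uf-K$. Inside a cell its derivative is $uF_x=-uu_t$, and its jump at $x_j$ is $-D_j$. ∎

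Fix a primitive $\Phi$ with
$$\Phi_x=u,\qquad\Phi_t=-f(u)-R.$$

When $\alpha=0$, the dissipation $D$ sees only the jumps of $u$. The next lemma recovers the jumps of its derivatives, up to a time derivative. It is the only place where the three cases differ.

**Lemma 5.** *There is a constant $C_0$ with the following property. For every $A\ge1$ there is $\delta_A\in(0,1]$ such that, if $|u|\le\delta_A$, there are step functions $H$ and $N\ge0$, with $H$ of class $C^1$ in time, satisfying*
$$H_t+A|J|^4+N\le C_0o^4+C_Ad,\qquad |H|\le C_A\min\{o^2,\ N+o^3\}.\tag{2.5}$$

*Proof.* *Case (III).* Lemma 3 gives $|J|^4\le Cd$. Take $H=N=0$ and $\delta_A=1$.

*Case (I).* Write $u=\bar u_j+\beta_j\xi$ on $I_j$, where $\xi\in(-1,1)$ is the reference coordinate. Test (1.1) with $\xi$, and use the error formula for the trapezoidal rule and Lemma 3:
$$\frac{|I_j|}3\dot\beta_j=\int_{-1}^1f(\bar u_j+\beta_j\xi)\,d\xi-\hat f_j-\hat f_{j+1}\le-\frac{2m}3\beta_j^2+C\sqrt{D_j+D_{j+1}}.$$
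Hence $\frac d{dt}\beta_j^3\le-c\beta_j^4+C(D_j+D_{j+1})$. Also $|J_j|^4\le C(\beta_{j-1}^4+\beta_j^4+D_j)$ and $|\beta_{j-1}|,|\beta_j|\le o_j$. Take $H_j=CA(\beta_{j-1}^3+\beta_j^3)$ with $C$ large, $N=0$ and $\delta_A=1$.

*Case (II).* Here $f'(0)=\pm1$. If $\delta_A\le m/2$, then $f'(0)f'\ge1/2$ on $[-\delta_A,\delta_A]$. Apply inverse inequalities to the polynomials in (2.3) and take jumps. This gives
$$\dot J^l_j=-f'(u_j^-)J_j^{l+1}+O(s_j)\qquad(0\le l\le k),\qquad J_j^{k+1}=0.$$
Put $a_l=2^{l^2}$. Since $a_{l-1}a_{l+1}=4a_l^2$,
$$a_l|J^lJ^{l+2}|\le\tfrac14a_{l-1}(J^l)^2+\tfrac14a_{l+1}(J^{l+2})^2.$$
Consequently
$$\sum_{l=0}^{k-1}a_l\big((J^{l+1})^2+J^lJ^{l+2}\big)\ge\tfrac12|J|^2-(J^0)^2.$$
Set $H=16f'(0)\sum_{l=0}^{k-1}a_lJ^lJ^{l+1}$. By the last assertion of Lemma 3,
$$H_t\le-4|J|^2+Cd+C|J|s\le-2|J|^2+C_0(d+o^4).$$
Take $N=|J|^2$. Since $|J|\le C\delta_A$, we can choose $\delta_A$ so that $A|J|^2\le1$. ∎

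## 3. The weighted relative entropy

Let $0<\lambda\le\lambda_0\le1$ and $\sigma\in\{1,-1\}$. On a subinterval of $[0,T]$, let $\zeta$ solve $\zeta_t+f(\zeta_x)=0$, with $v=\zeta_x$ Lipschitz and $|v|\le1$. Let $\chi>0$ be Lipschitz. Assume
$$|v_x|\le b,\qquad|\chi_t+f'(v)\chi_x|\le b\chi,\qquad|\chi_t|+|\chi_x|\le\gamma\chi,\tag{3.1}$$
where $0\le b=b(t)\le1$ and $0\le\gamma=\gamma(x,t)\le\lambda_0$. Define
$$e=u-v,\qquad W=\Phi-\zeta,\qquad G=\chi\exp(-\sigma\lambda W),$$
$$\langle g\rangle=\int_{\mathbb R}Gg\,dx,\qquad Y=\langle1\rangle.$$
In every application $G$ decays exponentially in $x$, uniformly on the time interval. This justifies the integrations by parts below.

Since $|G_x|\le3\lambda_0G$, the weight varies by a bounded factor over distances of order $1/\lambda_0$. In particular,
$$\sum_jG(x_j)D_j\ge c_1\langle d\rangle.$$

### The basic identity

Put
$$\mathcal F=f(u)-f(v)-f'(v)e,\qquad\mathcal Q=\int_0^ey\big(f'(v+y)-f'(v)\big)dy.$$
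Then $me^2/2\le\mathcal F\le Ce^2$ and $|\mathcal Q|\le C|e|^3$, and
$$W_x=e,\qquad W_t+f'(v)W_x=-\mathcal F-R.\tag{3.2}$$
Subtract $v$ times the first equation in (2.1) from the second. Using $v_t+f'(v)v_x=0$, we obtain
$$\Big(\frac{e^2}2\Big)_t+\Big(f'(v)\frac{e^2}2+\mathcal Q+eR-K\Big)_x=-\sum_jD_j\delta_{x_j}-v_x(\mathcal F+R).$$
Test this with $G$ and use (3.2):
$$\frac d{dt}\Big\langle\frac{e^2}2\Big\rangle+\sum_jG(x_j)D_j+\sigma\lambda\Big\langle e\mathcal Q-\frac{e^2}2\mathcal F\Big\rangle=\langle\mathcal R\rangle,\tag{3.3}$$
where
$$\mathcal R=-\sigma\lambda\Big(\frac{e^2}2R-eK\Big)+\frac{\chi_x}\chi(\mathcal Q+eR-K)+\frac{\chi_t+f'(v)\chi_x}\chi\,\frac{e^2}2-v_x(\mathcal F+R).$$
Convexity gives the quartic lower bound
$$e\mathcal Q-\frac{e^2}2\mathcal F=e\int_0^e\Big(y-\frac e2\Big)\Big(f'(v+y)-f'\big(v+\tfrac e2\big)\Big)dy\ge\frac m{12}e^4.\tag{3.4}$$
With $V=e^4+s^2$, the bounds (2.2) and (3.1) give
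$$|\mathcal R|\le C\lambda\big(e^2s+|e|s^{3/2}\big)+C\gamma V^{3/4}+CbV^{1/2}.\tag{3.5}$$
Finally, $\dot Y=\int\big(G_t+f'(v)G_x+f''(v)v_xG\big)dx$, so
$$\dot Y\le\sigma\lambda\langle\mathcal F+R\rangle+CbY.\tag{3.6}$$

### Absorbing the oscillation inside cells

**Lemma 6.** *We have*
$$\langle o^2\rangle\le C\langle e^2+b^2\rangle.\tag{3.7}$$
*If $n\ge1$ and $\lambda_0\le1/n$, then, with $C_3$ independent of $n$,*
$$\langle o^4\rangle\le C_3n^{-4}\langle e^4\rangle+C_n\langle|J|^4+b^4\rangle.\tag{3.8}$$

*Proof.* The inverse inequality for $u-v(x_j)$ gives $o_j^2\le C\int_{I_{j-1}\cup I_j}(e^2+b^2)$. This implies (3.7).

For (3.8), let $B_j=[x_j-n,x_j+n]$, and let $p$ be the polynomial equal to $u$ on $I_j$. Taylor expansion at successive interfaces gives
$$\sup_{B_j}|u-p|\le C_n\sum_{x_i\in B_j}|J_i|.$$
By scaling and equivalence of norms on $\mathbb P^k$,
$$\sup_{B_j}|p'|^4\le Cn^{-5}\int_{B_j}|p-v(x_j)|^4.$$
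On $B_j$ we have $|p-v(x_j)|\le|e|+|u-p|+nb$. Also $o_j\le2\sup_{B_j}|p'|+2\sup_{B_j}|u-p|$. Thus
$$o_j^4\le Cn^{-5}\int_{B_j}e^4+C_n\Big(b^4+\sum_{x_i\in B_j}|J_i|^4\Big).$$
Multiply by $\int_{I_j}G$ and sum over $j$. Each point lies in at most $Cn$ of the $B_j$. On the cells meeting $B_j$, the weight varies by a factor bounded independently of $n$. This gives (3.8). ∎

**Lemma 7 (main estimate).** *There are $\delta,\lambda_0\in(0,1]$ and $A\ge1$, depending only on $k,m,\rho,\Lambda$, with the following property. Suppose $|u|\le\delta$ and $\sigma=1$. With $H$ from Lemma 5, put $Z=\langle e^2/2+\lambda H\rangle$. Then*
$$\big|Z-\tfrac12\langle e^2\rangle\big|\le\tfrac14\langle e^2+b^2\rangle,\tag{3.9}$$
$$\dot Z+c\lambda\langle V\rangle\le C\mathcal E,\qquad\text{where }\ \mathcal E=\langle\lambda^{-1}b^2+\lambda^{-3}\gamma^4\rangle.\tag{3.10}$$

*Proof.* Let $\mu=m/96$. By (3.3)–(3.5) and Young's inequality,
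$$\frac d{dt}\Big\langle\frac{e^2}2\Big\rangle+c_1\langle d\rangle+4\mu\lambda\langle e^4\rangle\le C_1\lambda\langle s^2\rangle+C_1\mathcal E.\tag{3.11}$$

Leave $A$ free for now. We have $|G_t|\le gG$, where $g=\gamma+C\lambda(|e|+s)\le C\lambda_0$. Since $s$ is bounded, $g^4\le C(\gamma^4+\lambda_0^4V)$. If $\lambda_0$ is small in terms of $A$, then (2.5) and Young's inequality give
$$g|H|\le C_Ag(N+o^3)\le N+o^4+C_Ag^4\le N+\mu e^4+2s^2+C_A\gamma^4.$$
Hence, by (2.5) again,
$$\frac d{dt}\langle H\rangle+A\langle|J|^4\rangle\le\mu\langle e^4\rangle+(C_0+2)\langle o^4\rangle+C_A\langle d+\gamma^4\rangle.$$
Add $\lambda$ times this to (3.11), and add $\lambda\langle s^2\rangle$ to both sides. We get
$$\dot Z+c_1\langle d\rangle+\lambda\big\langle3\mu e^4+s^2+A|J|^4\big\rangle\le C_2\lambda\langle o^4\rangle+C_A\lambda\langle d\rangle+C_A\mathcal E,$$
where $C_2=C_0+C_1+3$ does not depend on $A$.

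Now choose the parameters in this order.

1. Fix $n$ so that $C_2C_3n^{-4}\le\mu$.
2. Set $A=\max\{1,C_2C_n\}$, with $C_n$ from (3.8), and set $\delta=\delta_A$.
3. Take $\lambda_0\le1/n$ small enough for the bound on $g|H|$ and for $C_A\lambda_0\le c_1$.

Then (3.8) absorbs the $o^4$ term, up to $C\lambda\langle b^4\rangle\le C\mathcal E$. This proves (3.10). Since $|H|\le C_Ao^2$, estimate (3.9) follows from (3.7) after decreasing $\lambda_0$. ∎

From now on $\delta$ and $\lambda_0$ are fixed. In Sections 4 and 5 we assume $|u|\le\delta$ on $[0,T]$.

## 4. Comparison with the Hopf–Lax formula

For $t>0$ and a $1$-Lipschitz function $\varphi$, put
$$\Gamma(x,t)=\max_{|a|\le1}\big(ax-tf(a)\big),\qquad S_t\varphi(x)=\inf_y\{\varphi(y)+\Gamma(x-y,t)\}.$$
The maximizer $a=\Gamma_x$ is the truncation of $(f')^{-1}(x/t)$ to $[-1,1]$. Therefore
$$\Gamma_t+f(\Gamma_x)=0,\quad|\Gamma_x|\le1,\quad|\Gamma_t|\le C,\quad0\le\Gamma_{xx}\le\frac1{mt},\quad\Gamma\ge|x|-Ct.$$

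For $x/t\in[f'(-1),f'(1)]$, the kernel $\Gamma$ equals the usual Hopf–Lax kernel $tf^*(x/t)$. Away from this range both kernels increase at rate at least $1$. So they give the same infimum for $1$-Lipschitz $\varphi$. By the Lax–Oleinik theorem [E, §3.4], $\partial_xS_t\varphi$ is the entropy solution with datum $\varphi'$.

From its definition, $S_t$ commutes with translations, is nonexpansive in the supremum norm, and satisfies
$$(S_t\varphi)_{xx}\le\frac1{mt}.\tag{4.1}$$

**Proposition 8.** *For $0\le t_0<t_1\le T$ and $\tau=t_1-t_0$,*
$$\|\Phi(\cdot,t_1)-S_\tau\Phi(\cdot,t_0)\|_\infty\le C\log(2+\tau).$$

*Proof.* Fix $\bar x$, write $\varphi=\Phi(\cdot,t_0)$, and put
$$B=1+\frac1m+\frac1{\lambda_0},\qquad\gamma=\frac1{B+\tau},\qquad\chi=\exp(-\gamma|x-\bar x|).$$
We make two choices of $\sigma,\zeta,b$. For both, (3.1) holds, $\gamma\le b\le1$, and $\int_{t_0}^{t_1}b\,dt\le C\log(2+\tau)$. For both we check that $-\sigma W(\cdot,t_0)\le C$. This gives $Y(t_0)\le C(1+\tau)$, and also the decay of $G$, because $|W_t|\le C$.

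We then prove that $Y(t_1)\le(2+\tau)^C$ for a fixed $\lambda$. Since $|W_x|\le2$, we have $\exp(-\sigma\lambda W(\bar x,t_1))\le CY(t_1)$, and hence
$$-\sigma W(\bar x,t_1)\le C\log(2+\tau).\tag{4.2}$$

*Lower bound.* Take $\sigma=1$, $\lambda=\lambda_0$, and the compression wave
$$\zeta=S_\tau\varphi(\bar x)-\Gamma(\bar x-x,\,B+t_1-t),\qquad b=\frac B{B+t_1-t}.$$
Since $S_\tau\varphi(\bar x)\le\varphi(x)+\Gamma(\bar x-x,\tau)$ for all $x$, we have $W(\cdot,t_0)\ge-C$.

Put $X=Z+bY$. By (3.9), $bY/2\le X\le CY$. Using (3.10), (3.6) and $\dot b\le b^2$,
$$\dot X\le-c\langle V\rangle+Cb\langle V^{1/2}\rangle+Cb^2Y\le Cb^2Y\le CbX.$$
Gronwall's inequality and $b(t_1)=1$ give $Y(t_1)\le(2+\tau)^C$. By (4.2),
$$\Phi(\bar x,t_1)\ge S_\tau\varphi(\bar x)-C\log(2+\tau).$$

*Upper bound.* Fix $y$. Take $\sigma=-1$ and the rarefaction wave
$$\zeta=\varphi(y)+\Gamma(x-y,\,B+t-t_0),\qquad b=\frac B{B+t-t_0}.$$
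Since $\varphi$ is $1$-Lipschitz, $W(\cdot,t_0)\le C$.

By (3.7), $\langle s^2\rangle\le C\langle e^2+d\rangle+CbY$. As $e$ and $s$ are bounded, (3.3) and (3.5) give
$$\frac d{dt}\Big\langle\frac{e^2}2\Big\rangle+c_1\langle d\rangle\le C\lambda\langle e^2+d\rangle+CbY.$$
Because $R=\Psi_x$, we have $|\langle R\rangle|=|\int G_x\Psi\,dx|\le C\langle(\lambda|e|+\gamma)s\rangle$. So (3.6) yields
$$\dot Y\le-\frac m2\lambda\langle e^2\rangle+C\lambda^2\langle e^2+d\rangle+CbY.$$
Let $X=Y+\kappa\langle e^2/2\rangle$. In the resulting bound for $\dot X$, the coefficients of $\langle e^2\rangle$ and $\langle d\rangle$ are
$$\lambda\big(-\tfrac m2+C\kappa+C\lambda\big)\quad\text{and}\quad-c_1\kappa+C\kappa\lambda+C\lambda^2.$$
Choose first $\kappa$ and then $\lambda\le\lambda_0$ so small that both are negative. Then $\dot X\le CbX$ and $Y\le X\le CY$, so again $Y(t_1)\le(2+\tau)^C$. By (4.2),
$$\Phi(\bar x,t_1)\le\varphi(y)+\Gamma(\bar x-y,\tau)+C\log(2+\tau).$$
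Take the infimum over $y$. ∎

## 5. From the primitive to the solution

The next estimate shows that $u$ is nearly constant wherever $\Phi$ is nearly affine.

**Proposition 9.** *There is a constant $\omega_0$ with the following property. Let $0<\tau\le t_1\le T$, $\omega\ge\omega_0\log(2+\tau)$, $L>0$ and $|a|\le1$. If*
$$\operatorname*{osc}_{|x-\bar x|\le L}\big(\Phi(x,t_1)-ax\big)\le\omega,$$
*then*
$$\int_{|x-\bar x|\le L/2}|u(x,t_1)-a|^2dx\le C\Big(\frac{\omega^2}L+\frac{\omega L}\tau\Big).$$

*Proof.* For $L<2\omega$ this follows from $|u-a|\le2$. Assume $L\ge2\omega$ and work on $[t_1-\tau,t_1]$.

Take $\sigma=1$, $\lambda=1/\omega$ and $\zeta=ax-f(a)t+\text{const}$, with the constant chosen so that $W(\bar x,t_1)=0$. Put $y=x-\bar x+f'(a)(t_1-t)$. We have $\Gamma(f'(a)r,r)=r(af'(a)-f(a))$ for $r>0$. So the upper bound in Proposition 8 gives
$$W(x,t)\ge W(\bar x+y,t_1)-C\log(2+\tau)\ge-C\omega-2(|y|-L)_+.\tag{5.1}$$

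Define
$$\ell(r)=\max\{L-r,\omega\},\qquad\chi=\exp\Big(-4\int_0^{|y|}\frac{dr}{\ell(r)}\Big).$$
Thus $\chi=(1-|y|/L)^4$ for $|y|\le L-\omega$, and beyond that $\chi$ decays at the exponential rate $4/\omega$. Conditions (3.1) hold with $b=0$ and $\gamma=C/\ell(|y|)$. If $\omega_0$ is large, then $\lambda,\gamma\le\lambda_0$. By (5.1),
$$G\le C\Big(\frac{\ell(|y|)}L\Big)^4\exp\Big(-\frac{2(|y|-L)_+}\omega\Big).$$
Therefore $Y\le CL$ and $\langle\gamma^4\rangle\le CL^{-3}$.

By (3.9) and the Cauchy–Schwarz inequality,
$$\tfrac14\langle e^2\rangle\le Z\le\langle e^2\rangle\le\big(CL\langle e^4\rangle\big)^{1/2}.$$
Hence (3.10) gives
$$\dot Z\le-\frac c{\omega L}Z^2+\frac{C\omega^3}{L^3}.$$
If $\dot Z\le-\kappa_1Z^2+\kappa_2$ on an interval of length $\tau$, then the final value of $Z$ is at most $\sqrt{\kappa_2/\kappa_1}+1/(\kappa_1\tau)$. Indeed, this expression, as a function of elapsed time, is a supersolution that starts at $+\infty$. So $Z(t_1)\le C(\omega^2/L+\omega L/\tau)$.

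At time $t_1$, on $|y|\le L/2$, we have $|W|\le\omega$ and $\chi\ge1/16$. Thus $G\ge c$ there, and the claim follows. ∎

## 6. Proof of Theorem 1

### Step 1: the uniform bound

Let $\eta=\|u(\cdot,0)\|_\infty\le C\varepsilon_0$. Suppose that $|u|\le\delta$ on $[0,T]$. We show that $|u|\le\delta/2$ there, provided $\varepsilon_0$ is small independently of $T$. Continuation then gives global existence and (1.3).

For $L\ge1$ put
$$g(L)=\sup_{x\in\mathbb R,\ 0\le t\le T}\frac{|\Phi(x+L,t)-\Phi(x,t)|}L.$$
Since $|\Phi_t|\le C$ and $T<\infty$, we have $\limsup_{L\to\infty}g(L)\le\eta$.

If $t\le L^2$, Proposition 8 shows that $\Phi(\cdot,t)$ is within $C\log(2+L)$ of the $\eta$-Lipschitz function $S_t\Phi(\cdot,0)$.

If $t>L^2$, then $\Phi(\cdot,t)$ is within $C\log(2+L)$ of $\varphi=S_{L^2}\Phi(\cdot,t-L^2)$. This function satisfies $|\varphi(x+2L)-\varphi(x)|\le2Lg(2L)$. By (4.1), for almost every $x$,
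$$\varphi(x\pm2L)\le\varphi(x)\pm2L\varphi'(x)+2/m.$$
Hence $|\varphi'|\le g(2L)+1/(mL)$.

Combining the two cases gives
$$g(L)\le\max\{\eta,g(2L)\}+\frac{C\log(2+L)}L.$$
Iterating over $L,2L,4L,\dots$, we obtain
$$g(L)\le\eta+\frac{C\log(2+L)}L.\tag{6.1}$$

Now let $L\ge2$ and suppose $\eta L\le1$. By (6.1), the oscillation of $\Phi(\cdot,t)$ on any interval of length $2L$ is at most $C\log(2+L)$. Apply Proposition 9 with $a=0$, $\tau=L^2$ and $\omega=C\log(2+L)$. The inverse inequality on one cell then gives
$$\|u(\cdot,t)\|_\infty^2\le\frac{C\log^2(2+L)}L\qquad\text{for }L^2\le t\le T.$$
Fix $L$ so that the right side is at most $\delta^2/4$.

For $t\le L^2$, use $\|u_t\|_\infty\le C\|u\|_\infty$, which follows from (1.1) and (1.2). It gives $\|u(\cdot,t)\|_\infty\le\eta\exp(CL^2)$. Finally, choose $\varepsilon_0\le1$ so that $\eta L\le1$ and $\eta\exp(CL^2)\le\delta/2$. This completes Step 1.

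### Step 2: the error in the primitive

Let $\phi_0$ be the primitive of $U_0$ that agrees with $\Phi(\cdot,0)$ at one mesh point. The projection preserves cell averages, so the two primitives agree at every mesh point. They therefore differ by at most $C$. Proposition 8 and nonexpansiveness give
$$\|\Phi(\cdot,t)-S_t\phi_0\|_\infty\le C\log(2+t).\tag{6.2}$$
Since $\partial_xS_t\phi_0=U(\cdot,t)$, this is (1.4) after undoing the scaling.

### Step 3: the $L^2$ error

Fix $t$, and define
$$\phi(x)=\int_0^1S_t\phi_0(x+y)\,dy,\qquad w=\phi'.$$
By (6.2) we can choose $\theta=C\log(2+t)$ so that
$$\theta\ge\max\{1,\omega_0\log(2+t)\},\qquad\|\Phi(\cdot,t)-\phi\|_\infty\le\theta.$$
We must show that $\int_{\mathcal I}|u-U|^2\le C\theta(1+|\mathcal I|/t)$. This is immediate if $t\le\theta$, so assume $t>\theta$.

Both $U(\cdot,t)$ and $w$ are bounded by $1$ and have derivative at most $1/(mt)$. Their variation on any interval $E$ is therefore at most $2+2|E|/(mt)$. In particular,
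$$\int_{\mathcal I}|U-w|^2\le C(1+|\mathcal I|/t).\tag{6.3}$$

Let $d\nu=(|w'|+1/t)\,dx$. Its density lies between $1/t$ and $3$. So we can partition $\mathbb R$ into consecutive intervals $E_i$, of lengths $\ell_i$, with
$$\ell_i\,\nu(E_i)=\theta.$$
These lengths satisfy $\sqrt{\theta/3}\le\ell_i\le\sqrt{\theta t}\le t$.

Let $r_i=\min\{\ell_{i-1},\ell_i,\ell_{i+1}\}$. Let $\tilde E_i$ be the closed $r_i$-neighbourhood of $E_i$, and let $a_i$ be a value of $w$ on $E_i$. Then
$$\int_{\tilde E_i}|w-a_i|\le3\ell_i\nu(E_i)+r_i\nu(E_{i-1})+r_i\nu(E_{i+1})\le5\theta.$$
So $\Phi(x,t)-a_ix$ has oscillation at most $7\theta$ on $\tilde E_i$.

Consider the lengths $L=2^{-n}|\tilde E_i|$ with $n\ge1$ and $L\ge r_i$. For each, take the one or two points $\bar x\in\tilde E_i$ at distance $L$ from $\partial\tilde E_i$. The intervals $[\bar x-L/2,\bar x+L/2]$ cover $E_i$. Apply Proposition 9 to each of them, with $\tau=t$ and $\omega=7\theta$, and sum the geometric series:
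$$\int_{E_i}|u-a_i|^2\le C\Big(\frac{\theta^2}{r_i}+\frac{\theta\ell_i}t\Big)\le C\theta\,\nu(E_{i-1}\cup E_i\cup E_{i+1}).$$
Also $\int_{E_i}|w-a_i|^2\le\ell_i\nu(E_i)^2=\theta\nu(E_i)$.

Sum over the $E_i$ that meet $\mathcal I$. These intervals and their neighbours lie in the $2t$-neighbourhood of $\mathcal I$, whose $\nu$-measure is at most $C(1+|\mathcal I|/t)$. Thus
$$\int_{\mathcal I}|u-w|^2\le C\theta(1+|\mathcal I|/t).$$
Together with (6.3), this gives (1.5) after undoing the scaling. ∎

## 7. Proof of Theorem 2

We first find a nonzero $z\in\mathbb P^k$ and a number $r$ such that
$$z(\pm1)=0,\qquad\int_{-1}^1(z^2-rz)\,p\,d\xi=0\quad\text{for all }p\in\mathbb P^{k-1}.\tag{7.1}$$

For $k=3$, take $z=(1-\xi^2)(1+\sqrt3\,\xi)$. Its moments against $1,\xi,\xi^2$ are $\frac43,\frac{4\sqrt3}{15},\frac4{15}$. Those of $z^2$ are $\frac{32}{21},\frac{32\sqrt3}{105},\frac{32}{105}$. So (7.1) holds with $r=8/7$.

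For even $k$, let $\mathcal P$ be the space of even polynomials of degree at most $k-2$, and let $\mathcal Z=(1-\xi^2)\mathcal P$. The $L^2$ pairing of $\mathcal Z$ with $\mathcal P$ is nondegenerate. So there is a continuous map $\mathcal T:\mathcal Z\to\mathcal Z$ defined by
$$\int_{-1}^1(\mathcal Tz-z^2)\,p\,d\xi=0\quad\text{for all }p\in\mathcal P.$$
Taking $p=1$ gives $\int\mathcal Tz=\int z^2>0$ for $z\ne0$. Hence $z\mapsto\mathcal Tz/\|\mathcal Tz\|_2$ maps the closed hemisphere
$$\Big\{z\in\mathcal Z:\ \|z\|_2=1,\ \int z\ge0\Big\}$$
continuously into itself. Brouwer's theorem gives $\mathcal Tz=rz$ for some $z\neq0$. This proves (7.1) for even $p$. For odd $p$ it holds by parity.

Put $\pi=\kappa(z-r/2)$, with $\kappa>0$ so small that $|\pi|\le\varepsilon$ on $[-1,1]$. Then $\pi$ is nonconstant, $\pi(-1)=\pi(1)$, and $f(\pi)-f(\pi(1))$ is orthogonal to $\mathbb P^{k-1}$.

Let $U_0^h$ equal $\pi$, in the reference coordinate, on every cell. This function is continuous, so every numerical flux equals $f(\pi(1))$. By the orthogonality, $U_0^h$ is a stationary solution of (1.1).

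The entropy solution $U^h$ is $h$-periodic, has mean $\bar\pi=\frac12\int_{-1}^1\pi$, and satisfies $U^h_x\le1/t$. Hence $|U^h(\cdot,1)-\bar\pi|\le h$, and
$$\lim_{h\to0}\|u_h(\cdot,1)-U^h(\cdot,1)\|_{L^2(0,1)}^2=\frac12\int_{-1}^1(\pi-\bar\pi)^2d\xi>0.\qquad∎$$
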